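\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Competitive erosion with a common source]{Competitive erosion with a common source\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study competitive erosion on $\Z^d$ with a common source. Red and blue particles leave the origin in turn, and each walks at random until it finds a site not of its own colour, which it repaints. For $d=1$, Ganguly, Levine and Sarkar \cite{GLS} proved that $n$ particles colour a number of sites of order $n^{1/4}$. The order of growth for $d\ge2$ has been an open problem.

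Our main result settles this problem in every dimension. With probability arbitrarily close to one, the coloured region lies between two balls whose radii are constant multiples of $n^{1/(2d+2)}$. In the plane, the number of coloured sites is therefore of order $n^{1/3}$. The difficulty is that almost all the activity takes place near the origin, where it masks the much slower motion at large distances. We separate the two by an energy defined through a double obstacle problem, which is dissipated far from the origin and is nearly insensitive to what happens close to it.

We also show that the expected fraction of particles which stop beyond distance $r$ is of order $r^{-d-2}$, that the coloured region has no deterministic limit shape, and that the two colours separate on the scale of the whole region.
\end{abstract}

\maketitle

\section{Introduction}

Growth processes driven by random walks are the lattice counterparts of moving boundary problems of Hele-Shaw type. When a single species is present, the occupied region can only expand, and its shape is by now well understood. Much less is known when two species take sites from each other, because the territory of each may then advance and retreat many times. Competitive erosion, introduced by Propp in 2003 (see \cite{GLPP,GP}), is a basic model of this kind.

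This paper is concerned with the case where both species are emitted from the origin of $\Z^d$. Each site $x\ne0$ has a colour $\sigma_k(x)\in\{1,-1,0\}$ at time $k$, where $1$ means red, $-1$ means blue and $0$ means uncoloured. Initially $\sigma_0\equiv0$. The $k$-th particle has colour $\ep_k:=(-1)^{k-1}$ and follows a simple random walk $(S^k_j)_{j\ge0}$ with $S_0^k=0$, independent of all the other walks. The colouring evolves by the rule
\begin{equation}\label{model}
\begin{cases}
\tau_k:=\min\big\{j\ge1:\ S_j^k\ne0,\ \sigma_{k-1}(S_j^k)\ne\ep_k\big\},\\[2pt]
X_k:=S^k_{\tau_k},\\[2pt]
\sigma_k(X_k):=\ep_k,\qquad \sigma_k(x):=\sigma_{k-1}(x)\ \text{ for }x\ne X_k .
\end{cases}
\end{equation}
The origin is never painted and does not stop any particle. We call
\[
A_n:=\{0,X_1,\dots,X_n\}\qquad\text{and}\qquad R_n:=\max_{x\in A_n}|x|
\]
the coloured region and its radius. A particle enlarges the region only if it reaches an uncoloured site without meeting the opposite colour on the way. Our aim is to find how fast $A_n$ grows.

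The planar version of \eqref{model} appears, with a simulation, among the directions for future work in \cite{GLPP}. The case $d=1$ was solved in \cite{GLS}: there $|A_n|$ is of order $n^{1/4}$, and the rescaled colouring has a random limit described by alternating extrema of Brownian motion. That analysis uses the fact that on each half-line the colours form a stack of intervals, which is modified only from the inside. No such description is available for $d\ge2$, and to our knowledge the order of growth has not been determined in any of these dimensions.

We first review the neighbouring models, and then state our results.

\subsection{Internal aggregation and competitive erosion}
If all particles in \eqref{model} are given the same colour, one obtains internal diffusion limited aggregation. Lawler, Bramson and Griffeath \cite{LBG} proved that its cluster is asymptotically a Euclidean ball of volume $n$, and the deviations from the ball are at most logarithmic \cite{AG,JLS}. With several sources, the limit shape is given by an obstacle problem \cite{LP}, or equivalently by partial balayage \cite{GS}. These works use the abelian property of the model or the fact that an occupied site stays occupied. The colouring \eqref{model} depends on the order in which the particles are sent, and its sites keep changing colour.

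Competitive erosion was first analysed on finite graphs with two well separated sources. In \cite{GLPP} it was shown that a flat interface forms on the discrete cylinder. Ganguly and Peres \cite{GP} treated smooth simply connected planar domains, where the stationary interface is a level curve of a Neumann Green function. Viklund and Witt Nystr\"om \cite{VW} proposed a continuum model with any number of competing droplets and related its stationary states to quadratic differentials. In all these situations the large-scale picture is deterministic.

With a common source, the two streams of particles cancel to leading order, and the growth is produced by fluctuations alone. Neither a limit shape nor a stationary interface is then available as a guide.

\subsection{Main results}
Throughout the paper $d\ge2$, $B_r:=\{x\in\Z^d:|x|<r\}$, and
\[
\rho_n:=n^{1/(2d+2)} .
\]
The letters $c$ and $C$ stand for positive constants that depend only on $d$, unless other dependence is indicated. Their values may change from line to line.

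\begin{theorem}[Growth of the coloured region]\label{T1}
The following conclusions hold for the process \eqref{model}.
\begin{itemize}
\item[{\rm (i)}] For every $p>0$ there is $K=K(d,p)$ such that
\[
\PP\big(B_{\rho_n/K}\subset A_n\subset B_{K\rho_n}\big)\ge1-p\qquad\text{for all }n\ge1 .
\]
\item[{\rm (ii)}] $c\,n^{d/(2d+2)}\le\E|A_n|\le C\,n^{d/(2d+2)}$ for all $n\ge1$.
\item[{\rm (iii)}] Almost surely,
\[
\lim_{n\to\infty}\frac{\log R_n}{\log n}=\frac1{2d+2},\qquad
\lim_{n\to\infty}\frac{\log|A_n|}{\log n}=\frac d{2d+2}.
\]
\end{itemize}
\end{theorem}

Putting $d=1$ in these formulas gives the exponent $1/4$ of \cite{GLS}. The next result describes how far a typical particle travels, on all scales up to the size of the region.

\begin{theorem}[Power law for the displacement]\label{T2}
We have $\E(\tau_1+\dots+\tau_n)\le Cn$. Moreover,
\[
c\,r^{-d-2}\le\frac1n\sum_{k=1}^n\PP(|X_k|\ge r)\le C\,r^{-d-2}\qquad\text{for }1\le r\le c\rho_n .
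\]
\end{theorem}

To measure the separation of the two colours we use the first moment
\[
P_k:=\sum_{x\ne0}\sigma_k(x)\,x .
\]
For a colouring of $B_{K\rho_n}$ this is $O(\rho_n^{d+1})$, and it is $o(\rho_n^{d+1})$ if the colours are evenly mixed on a scale $o(\rho_n)$.

\begin{theorem}[Large-scale randomness and separation]\label{T3}
\mbox{}
\begin{itemize}
\item[{\rm (i)}] For every $K>0$ we have $\liminf_{n\to\infty}\PP(R_n\ge K\rho_n)>0$. There is no deterministic sequence $(a_n)$ such that $R_n/a_n\to1$ in probability.
\item[{\rm (ii)}] $\displaystyle\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \PP\Big(\max_{k\le n}|P_k|\le\delta\rho_n^{d+1}\Big)=0$.
\end{itemize}
\end{theorem}

We do not prove that the rescaled colouring converges in law.

The exponent comes from a conservation law. The sum $\sum_{k\le n}\ep_kX_k$ is a martingale, the analogue of one used in \cite{GLS}, and it fluctuates by at least $\sqrt n$. The particles that stop at a given site alternate in colour, so the same sum is $O(R_n^{d+1})$. This forces $R_n$ to be at least of order $\rho_n$.

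The real task is the matching upper bound. In Section 2 we regard the stopped particles as electric charges and show that their energy is dissipated by the walks. This bounds the total number of steps by $Cn$ on average. Lyapunov functions built from the Green function were used for separated sources in \cite{GP}, and our energy is the lattice form of the $H^{-1}$ norm familiar from nonlinear diffusion \cite{Br}. It is too crude for Theorem \ref{T1}, since every particle feeds a fixed amount of energy into the neighbourhood of the origin.

The new idea, in Section 3, is to replace the energy by the squared distance to a convex set defined by two obstacles. By the maximum principle, the gradient of this functional vanishes on a large ball around the origin and has almost the right sign everywhere else. It follows that the expected number of steps taken outside $B_r$ is at most $Cnr^{-d}$ for $r\le 2\rho_n$. From this estimate we derive Theorem \ref{T1} in Section 4, and Theorems \ref{T2} and \ref{T3} in Section 5.

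\section{Energy estimate on the whole lattice}

We begin by fixing notation. The number $n$ of particles is fixed, and $\rho:=\rho_n$. The symbol $\sum_{k,j}$ denotes summation over all steps of the first $n$ particles, that is, over $1\le k\le n$ and $0\le j<\tau_k$. For $r\ge0$ we put
\begin{align*}
D(r)&:=\E\sum_{k,j}\one\{S_j^k\notin B_r\},\qquad
V(r):=\E\sum_{k\le n}|X_k|^2\,\one\{X_k\notin B_r\},\\
Z(r)&:=\#\big\{k\le n:\ S_j^k\notin B_r\text{ for some }j\le\tau_k\big\}.
\end{align*}
Since $B_0$ is empty, $D(0)$ is the expected total number of steps. We write $\one_x$ for the indicator function of the site $x$, and
\[
\Delta f(x):=\frac1{2d}\sum_{y\sim x}\big(f(y)-f(x)\big).
\]

The set $A_n$ is connected and has at most $n+1$ points. Hence $(X_1,\dots,X_n)$ takes finitely many values, and each $\tau_k$ is at most the exit time from a fixed finite set. This makes the quantities above finite and justifies our uses of optional stopping. In particular, if the function $F$ on $\Z^d$ is determined by $X_1,\dots,X_{k-1}$, then
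\begin{equation}\label{dynkin}
\E\big[F(X_k)-F(0)\big]=\E\sum_{j<\tau_k}\Delta F(S_j^k).
\end{equation}

\begin{proposition}[Total number of steps]\label{P-total}
$D(0)\le Cn$.
\end{proposition}

The proof uses some potential theory and four lemmas, all of which are needed again in Section 3.

Let $g$ be the Green function of simple random walk if $d\ge3$, and minus the potential kernel if $d=2$. Then $\Delta g=-\one_0$, and by \cite[Theorems 4.3.1 and 4.4.4]{LL},
\begin{equation}\label{g}
g(x)=\begin{cases}
a_d|x|^{2-d}+O(|x|^{-d}),&d\ge3,\\[2pt]
-\frac2\pi\log|x|-a_2+O(|x|^{-2}),&d=2,
\end{cases}
\end{equation}
with constants $a_d>0$. Consequently there is $b_d>0$ such that, for unit vectors $e\in\Z^d$ and $x\ne0$,
\begin{equation}\label{gradg}
g(x-e)-g(x)=b_d\,\frac{x\cdot e}{|x|^d}+O(|x|^{-d}).
\end{equation}

Let $\cM$ be the space of finitely supported functions $\eta:\Z^d\to\R$ with $\sum_x\eta(x)=0$. For $\eta\in\cM$ put $G\eta:=g*\eta$, so that $\Delta G\eta=-\eta$. We equip $\cM$ with the inner product
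\[
\langle\eta,\zeta\rangle:=\sum_x\zeta(x)\,G\eta(x)=\int\frac{\hat\eta\,\overline{\hat\zeta}}{\lambda},
\qquad \lambda(\xi):=1-\frac1d\sum_{i=1}^d\cos\xi_i ,
\]
and write $\|\cdot\|$ for its norm. Here and below, integrals are over $[-\pi,\pi]^d$ with normalised Lebesgue measure, and $\lambda(\xi)\ge c|\xi|^2$ on this cube. For $\eta\in\cM$ and finitely supported $f$,
\begin{equation}\label{basic}
\langle\Delta f,\eta\rangle=-\sum_xf(x)\eta(x),\qquad
\|\eta\|^2=\frac1{2d}\sum_{\{x,y\}:\,x\sim y}\big(G\eta(x)-G\eta(y)\big)^2 .
\end{equation}
We also use the norm $\|\eta\|_*^2:=\int|\hat\eta|^2\lambda^{-3/2}$. The increments of $g$ are bounded, and $|\xi|^{-1}$ is integrable because $d\ge2$. Therefore
\begin{equation}\label{dipole}
\|\one_x-\one_y\|^2\le C|x-y|\ \text{ for all }x,y,\qquad
\|\one_x-\one_y\|_*^2\le C\ \text{ for }x\sim y .
\end{equation}

Define the charge and the signed odometer by
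\[
\nu_k:=\sum_{i\le k}\ep_i(\one_{X_i}-\one_0)\in\cM,\qquad
v:=\sum_{k,j}\ep_k\one_{S_j^k},
\]
and set
\[
Q(r):=\E\sum_{k,j}\ep_k\nu_{k-1}(S_j^k)\,\one\{S_j^k\notin B_r\}.
\]
The function $\nu_k$ is supported in $A_k$, and $v$ is supported in $A_n$. For $x\in A_n\setminus\{0\}$ let $\kappa(x)$ be the first colour that $x$ receives, and put $\kappa(0):=-1$.

\begin{lemma}[Sign of the charge]\label{L-sign}
We have $|\nu_k|\le1$ and
\begin{equation}\label{nu}
2\nu_k=\sigma_k+\kappa\quad\text{on }A_k\setminus\{0\}.
\end{equation}
For $0\le j<\tau_k$ we have $\ep_k\nu_{k-1}(S_j^k)\ge0$. Moreover, for $r\ge0$,
\begin{equation}\label{DQ}
D(r)\le2Q(r)+\E\sum_{x\notin B_r}|v(x)| .
\end{equation}
\end{lemma}

\begin{proof}
The particles that stop at a site $x\ne0$ alternate in colour, beginning with $\kappa(x)$ and ending with $\sigma_k(x)$. This gives \eqref{nu}. At the origin, $\nu_{k-1}(0)$ equals $0$ for odd $k$ and $-1$ for even $k$, so that $2\nu_{k-1}(0)=\ep_k+\kappa(0)$. Thus $|\nu_k|\le1$.

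For $j<\tau_k$, the site $S_j^k$ is either the origin or has colour $\ep_k$. In both cases
\[
2\ep_k\nu_{k-1}(S_j^k)=1+\ep_k\kappa(S_j^k)\ge0 .
\]
Summing over the steps taken from outside $B_r$ yields
\[
2Q(r)=D(r)+\E\sum_{x\in A_n\setminus B_r}\kappa(x)v(x),
\]
and \eqref{DQ} follows.
\end{proof}

For $\Lambda\subset\Z^d$ let
\[
m^\Lambda:=\sum_{k,j}\ep_k\one\{S_j^k\in\Lambda\}\big(\one_{S_{j+1}^k}-\one_{S_j^k}-\Delta\one_{S_j^k}\big)\in\cM,
\qquad m:=m^{\Z^d}.
\]
Telescoping along each walk, we obtain
\begin{equation}\label{v-eq}
-\Delta v=m-\nu_n .
\end{equation}

\begin{lemma}\label{L-mart}
Let $q$ be a nonnegative quadratic form on $\cM$ such that $q(\one_{y'}-\one_y)\le b$ whenever $y\in\Lambda$ and $y'\sim y$. Then
\[
\E\,q(m^\Lambda)\le b\,\E\sum_{k,j}\one\{S_j^k\in\Lambda\}.
\]
\end{lemma}

\begin{proof}
Given all earlier steps, $\one_{S_{j+1}^k}-\one_{S_j^k}$ has mean $\Delta\one_{S_j^k}$. The terms of $m^\Lambda$, taken in chronological order, are therefore martingale differences, and they are orthogonal for $\E q$. Subtracting the conditional mean does not increase the conditional expectation of $q$, so each step from $\Lambda$ contributes at most $b$.
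\end{proof}

\begin{lemma}\label{L-exit}
We have $V(0)=D(0)$, and
\begin{align}
&V(2r)\le16D(r),\qquad \E Z(2r)\le4r^{-2}D(r)&&\text{for }r\ge2,\label{VD}\\
&\E|A_n|^{1+2/d}\le C\big(V(r)+(1+r)^{d+2}\big)&&\text{for }r\ge0.\label{AV}
\end{align}
\end{lemma}

\begin{proof}
The first identity is \eqref{dynkin} with $F(x)=|x|^2$. Next let $h(x):=((|x|-r-1)^+)^2$. This is the squared distance to a Euclidean ball, so its gradient is $2$-Lipschitz and $\Delta h\le1$. Also $\Delta h=0$ on $B_r$. For $|x|\ge2r\ge4$ we have $h(x)\ge|x|^2/16$ and $h(x)\ge r^2/4$. Applying \eqref{dynkin} to $h$ gives the first inequality in \eqref{VD}. The second follows in the same way if we also stop each walk on leaving $B_{2r}$.

If $|A_n|\ge C(1+r)^d$ with $C$ large, then at least half of the points of $A_n$ satisfy $|x|\ge c|A_n|^{1/d}>r$. Each such point equals some $X_k$ with $k\le n$. This proves \eqref{AV}.
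\end{proof}

The last lemma is a Faber--Krahn type inequality, proved by the Fourier splitting argument of Nash \cite{Na}. The extra factor $a^{-1/(2d)}$ will make the martingale term in \eqref{v-eq} harmless.

\begin{lemma}\label{L-nash}
Let $a\ge1$, and let $F$ be supported on at most $a$ sites. If $-\Delta F=\zeta+\eta$ with $\zeta,\eta\in\cM$, then
\[
\sum_x|F(x)|\le Ca^{\frac12+\frac1d}\big(\|\zeta\|+a^{-\frac1{2d}}\|\eta\|_*\big).
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $|\hat F|^2\le(\sum|F|)^2\le a\sum F^2$. Take $L=Ca^{1/d}$ so that $\{|\xi|<1/L\}$ has normalised measure at most $1/(2a)$. By Plancherel's identity,
\[
\sum F^2\le2\int_{|\xi|\ge1/L}|\hat F|^2
\le4\int_{|\xi|\ge1/L}\frac{|\hat\zeta|^2+|\hat\eta|^2}{\lambda^2}
\le C\big(L^2\|\zeta\|^2+L\|\eta\|_*^2\big).
\]
Now use $\sum|F|\le(a\sum F^2)^{1/2}$ once more.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{P-total}]
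Expanding the square, we have
\[
\|\nu_k\|^2-\|\nu_{k-1}\|^2=2\ep_k\big(G\nu_{k-1}(X_k)-G\nu_{k-1}(0)\big)+\|\one_{X_k}-\one_0\|^2 .
\]
We take expectations, use \eqref{dynkin} and \eqref{dipole}, and sum over $k$. Since $V(0)=D(0)$, this gives
\begin{equation}\label{energy0}
\E\|\nu_n\|^2+2Q(0)\le C\,\E\sum_{k\le n}|X_k|\le C\sqrt{nD(0)} .
\end{equation}
Both terms on the left are nonnegative.

Let $\ell\ge1$. Apply Lemma \ref{L-nash} to \eqref{v-eq} with $a=|A_n|+\ell^d$, $\zeta=-\nu_n$ and $\eta=m$. By \eqref{AV}, $\E a^{1+2/d}\le C(D(0)+\ell^{d+2})$. By Lemma \ref{L-mart} and \eqref{dipole}, $\E\|m\|_*^2\le CD(0)$. Hence
\begin{align*}
\E\sum_x|v(x)|&\le C\big(D(0)+\ell^{d+2}\big)^{1/2}\big(\E\|\nu_n\|^2+\ell^{-1}D(0)\big)^{1/2}\\
&\le\tfrac14\big(D(0)+\ell^{d+2}\big)+C\,\E\|\nu_n\|^2+C\ell^{-1}D(0).
\end{align*}
Fix $\ell=\ell(d)$ so that the last term is at most $D(0)/4$. Then \eqref{DQ} and \eqref{energy0} give $D(0)\le C+C\sqrt{nD(0)}$, and so $D(0)\le Cn$.
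\end{proof}

\section{Energy estimate outside a ball}

This section contains the main estimate of the paper.

\begin{theorem}[Number of steps outside a ball]\label{T-main}
For $0<r\le2\rho$ we have
\[
D(r)\le Cnr^{-d},\qquad V(r)\le Cnr^{-d},\qquad \E Z(r)\le Cnr^{-d-2}.
\]
\end{theorem}

\subsection{The truncated energy}
Let $s\ge1$ and $\eta\in\cM$. There is a unique function $f$ supported in $B_s$ such that $\eta+\Delta f=0$ on $B_s$. We put
\[
\Pi_s\eta:=\eta+\Delta f ,
\]
which is the classical balayage of $\eta$ out of $B_s$. By \eqref{basic}, $\Delta f$ is orthogonal to every element of $\cM$ that vanishes on $B_s$. Thus $\Pi_s$ is the orthogonal projection onto the space of such elements, and $\Pi_s\Delta f=0$ for every $f$ supported in $B_s$.

\begin{lemma}\label{L-sweep}
Let $s\ge1$. If $y\in B_{s/2}$ and $y'\sim y$, then
\begin{equation}\label{sweep1}
\|\Pi_s(\one_{y'}-\one_y)\|^2\le Cs^{-d}.
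\end{equation}
For every $x\in\Z^d$,
\begin{equation}\label{sweep2}
\|\Pi_s(\one_x-\one_0)\|^2\le Cs^{-d}|x|^2+Cs^{-1}|x|^2\,\one\{x\notin B_{s/2}\}.
\end{equation}
\end{lemma}

\begin{proof}
For $s\le16$, \eqref{sweep1} follows from \eqref{dipole}, so let $s>16$. Put $\zeta:=\Pi_s(\one_{y'}-\one_y)$ and $h(x):=G\zeta(x+y'-y)-G\zeta(x)$. Then $\Delta h=0$ on $B_{s-1}$, and
\[
h(y)=\langle\zeta,\one_{y'}-\one_y\rangle=\|\zeta\|^2,\qquad \sum_xh(x)^2\le2d\|\zeta\|^2 .
\]
A walk started at the centre of a ball of radius $t\ge1$ leaves it at any given site with probability at most $Ct^{1-d}$; see \cite[Lemma 6.3.7]{LL}. By the mean value property and Jensen's inequality,
\[
h(y)^2\le Cs^{1-d}\sum_{t\le|x-y|<t+1}h(x)^2\qquad\text{for integers }t\in[s/8,s/4].
\]
Averaging over $t$ gives $\|\zeta\|^4\le Cs^{-d}\|\zeta\|^2$, which is \eqref{sweep1}.

A site $x\in B_{s/2}$ is joined to $0$ by a lattice path in $B_{s/2}$ of length at most $\sqrt d\,|x|$. For such $x$, \eqref{sweep2} follows from \eqref{sweep1} and the triangle inequality. For $x\notin B_{s/2}$ it follows from \eqref{dipole}, since $|x|\le2|x|^2/s$.
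\end{proof}

Next we construct the obstacle. It must be strongly superharmonic near the origin, while its Laplacian may have only a small positive part.

\begin{lemma}[The obstacle]\label{L-barrier}
For every $\theta\in(0,1)$ there exist $\delta\in(0,1)$ and $r_0\ge8/\delta$, depending on $\theta$ and $d$, with the following property. For each $r\ge r_0$ there is $\psi:\Z^d\to[0,\infty)$, supported in $B_{3r/2}$, such that
\[
\Delta\psi\le-1\ \text{ on }B_{\delta r},\qquad
\Delta\psi\le0\ \text{ on }B_r,\qquad
\Delta\psi\le\theta\ \text{ on }\Z^d .
\]
\end{lemma}

\begin{proof}
Write $\Delta_{\R^d}$ for the usual Laplacian. For $\delta\in(0,1)$ let
\[
L_\delta(x):=\log\frac9{|x|^2+\delta^2},\qquad x\in\R^d .
\]
This function is positive for $|x|\le2$, and
\[
\Delta_{\R^d}L_\delta=-\frac{2(d-2)|x|^2+2d\delta^2}{(|x|^2+\delta^2)^2}<0 .
\]
In particular $\Delta_{\R^d}L_\delta\le-\delta^{-2}$ for $|x|\le\delta$. Fix a smooth $\chi\ge0$ which equals $1$ for $|x|\le5/4$ and $0$ for $|x|\ge3/2$. The $C^2$ norm of $L_\delta$ on $\{1\le|x|\le2\}$ is bounded independently of $\delta$, so $\Delta_{\R^d}(\chi L_\delta)\le C_0$ on $\R^d$ with $C_0=C_0(d)\ge1$.

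Put $w:=\frac\theta{2C_0}\chi L_\delta$ with $\delta^2:=\theta/(4C_0)$. Then $\Delta_{\R^d}w\le-2$ for $|x|\le\delta$, $\Delta_{\R^d}w<0$ on the compact set $\{|x|\le1\}$, and $\Delta_{\R^d}w\le\theta/2$ everywhere. For $\psi(x):=2dr^2w(x/r)$, Taylor's formula gives
\[
\sup_{x\in\Z^d}\big|\Delta\psi(x)-(\Delta_{\R^d}w)(x/r)\big|\to0\qquad\text{as }r\to\infty ,
\]
and the lemma follows.
\end{proof}

With $\theta,\delta,r$ and $\psi$ as in Lemma \ref{L-barrier}, we define the truncated energy
\[
\Psi(\eta):=\min\big\{\|\eta+\Delta f\|^2:\ |f|\le\psi\text{ on }\Z^d\big\},\qquad\eta\in\cM .
\]
This is the minimum of a strictly convex function on a finite-dimensional compact convex set. We write $\mu[\eta]:=\eta+\Delta f$, where $f$ is the minimiser.

\begin{lemma}[Properties of the truncated energy]\label{L-Psi}
Let $\eta,\eta'\in\cM$ satisfy $|\eta|,|\eta'|\le1$, and let $\mu=\mu[\eta]$.
\begin{itemize}
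\item[{\rm (i)}] $\mu=0$ on $B_{\delta r}$, $\mu=\eta$ outside $B_{2r}$, and $\|\Pi_{2r}\eta\|^2\le\Psi(\eta)$.
\item[{\rm (ii)}] If $\ep\in\{1,-1\}$ and $\ep\eta(x)\ge0$, then $\ep\mu(x)\ge-\theta\,\one\{x\notin B_r\}$.
\item[{\rm (iii)}] $\Psi(\eta')\le\Psi(\eta)+2\langle\mu,\eta'-\eta\rangle+\|\Pi_{\delta r}(\eta'-\eta)\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f$ be the minimiser for $\eta$. By \eqref{basic}, replacing $f$ by $f+t\one_x$ changes $\|\eta+\Delta f\|^2$ by $-2t\mu(x)+O(t^2)$. Hence $\mu(x)>0$ forces $f(x)=\psi(x)$. In that case $f-\psi$ has a maximum at $x$, so $\Delta f(x)\le\Delta\psi(x)$. Together with the symmetric argument, this shows that
\begin{equation}\label{contact}
\pm\mu(x)>0\quad\Longrightarrow\quad\pm\mu(x)\le\pm\eta(x)+\Delta\psi(x).
\end{equation}
On $B_{\delta r}$ the right-hand side is at most $0$, so $\mu=0$ there. Since $f$ is supported in $B_{3r/2}$ and $r\ge2$, we have $\mu=\eta$ outside $B_{2r}$ and $\Pi_{2r}\eta=\Pi_{2r}\mu$. This proves (i).

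If $\ep\eta(x)\ge0$ and $\ep\mu(x)<0$, then \eqref{contact} gives $-\ep\mu(x)\le\Delta\psi(x)$. This proves (ii).

For (iii), put $\beta:=\eta'-\eta$ and $\mu':=\mu[\eta']=\eta'+\Delta f'$. The minimality of $f'$ on the segment from $f'$ to $f$ gives $\langle\mu',\Delta f-\Delta f'\rangle\ge0$, that is, $\langle\mu',\mu'-\mu\rangle\le\langle\mu',\beta\rangle$. Therefore
\begin{align*}
\|\mu'\|^2-\|\mu\|^2&=2\langle\mu',\mu'-\mu\rangle-\|\mu'-\mu\|^2\\
&\le2\langle\mu,\beta\rangle+2\langle\mu'-\mu,\beta\rangle-\|\mu'-\mu\|^2 .
\end{align*}
By (i), $\mu'-\mu$ vanishes on $B_{\delta r}$, so $\langle\mu'-\mu,\beta\rangle=\langle\mu'-\mu,\Pi_{\delta r}\beta\rangle$. The last two terms thus add up to at most $\|\Pi_{\delta r}\beta\|^2$.
\end{proof}

\subsection{Iteration over scales}

\begin{proof}[\bf Proof of Theorem \ref{T-main}]
Let $\theta\in(0,1)$, to be chosen below, and let $\delta$, $r\ge r_0$ and $\Psi$ be as above. Constants that also depend on $\theta$ are denoted by $C_\theta$.

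\smallskip
{\bf Step 1:} We show that
\begin{equation}\label{step1}
\E\|\Pi_{2r}\nu_n\|^2+2Q(2r)\le2\theta D(r)+C_\theta\big(nr^{-d}+r^{-1}D(\delta r/4)\big).
\end{equation}

Put $\mu_k:=\mu[\nu_k]$. By Lemma \ref{L-Psi} (iii),
\[
\Psi(\nu_k)-\Psi(\nu_{k-1})\le2\ep_k\big(G\mu_{k-1}(X_k)-G\mu_{k-1}(0)\big)+\|\Pi_{\delta r}(\one_{X_k}-\one_0)\|^2 .
\]
We take expectations and sum over $k$. Since $\Psi(\nu_0)=0$, \eqref{dynkin} and \eqref{sweep2} yield
\[
\E\Psi(\nu_n)+2\E\sum_{k,j}\ep_k\mu_{k-1}(S_j^k)\le C_\theta\big(r^{-d}V(0)+r^{-1}V(\delta r/2)\big).
\]
By Lemma \ref{L-sign}, $\ep_k\nu_{k-1}(S_j^k)\ge0$ at every step. Parts (i) and (ii) of Lemma \ref{L-Psi} then give
\[
\E\sum_{k,j}\ep_k\mu_{k-1}(S_j^k)\ge Q(2r)-\theta D(r),\qquad \Psi(\nu_n)\ge\|\Pi_{2r}\nu_n\|^2 .
\]
Finally, $V(0)\le Cn$ by Proposition \ref{P-total}, and $V(\delta r/2)\le16D(\delta r/4)$ by \eqref{VD}. This proves \eqref{step1}.

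\smallskip
{\bf Step 2:} We show that, with $C$ independent of $\theta$,
\begin{equation}\label{step2}
D(2r)\le4Q(2r)+C\big(\E\|\Pi_{2r}\nu_n\|^2+nr^{-d}+r^{-1}D(r)\big)+r^{d+2}.
\end{equation}

Split $m=m^{\rm in}+m^{\rm out}$, where $m^{\rm in}:=m^{B_r}$. By Lemma \ref{L-mart}, \eqref{sweep1}, \eqref{dipole} and Proposition \ref{P-total},
\begin{equation}\label{m-split}
\E\|\Pi_{2r}m^{\rm in}\|^2\le Cnr^{-d},\qquad \E\|m^{\rm out}\|_*^2\le CD(r).
\end{equation}
Write $\Pi_{2r}(m^{\rm in}-\nu_n)=m^{\rm in}-\nu_n+\Delta f$ with $f$ supported in $B_{2r}$, and let $F:=v-f$. Then $F=v$ outside $B_{2r}$, and by \eqref{v-eq},
\[
-\Delta F=\Pi_{2r}(m^{\rm in}-\nu_n)+m^{\rm out}.
\]
The function $F$ is supported on at most $a:=|A_n|+|B_{2r}|$ sites, and $a\ge cr^d$. By \eqref{AV} and \eqref{VD},
\[
\E a^{1+2/d}\le C\big(V(4r)+r^{d+2}\big)\le C\big(D(2r)+r^{d+2}\big).
\]
Lemma \ref{L-nash}, the Cauchy--Schwarz inequality and \eqref{m-split} now give
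\[
\E\sum_{x\notin B_{2r}}|v(x)|\le C\big(D(2r)+r^{d+2}\big)^{\frac12}\big(\E\|\Pi_{2r}\nu_n\|^2+nr^{-d}+r^{-1}D(r)\big)^{\frac12}.
\]
We insert this in \eqref{DQ} and use Young's inequality to absorb $D(2r)$ on the left. The result is \eqref{step2}.

\smallskip
{\bf Step 3:} We close the estimate.

If $r\le\rho$, then $r^{d+2}\le nr^{-d}$. Since $D$ is nonincreasing, \eqref{step1} and \eqref{step2} imply
\begin{equation}\label{rec}
D(2r)\le C_1\theta D(r)+C_\theta\big(nr^{-d}+r^{-1}D(\delta r/4)\big)\qquad\text{for }r_0\le r\le\rho,
\end{equation}
where $C_1\ge1$ depends only on $d$. Fix $\theta:=2^{-d-2}/C_1$. Then $\delta$, $r_0$ and $C_\theta$ depend only on $d$ as well. Let
\[
H:=\sup_{0<s\le2\rho}\frac{s^dD(s)}n<\infty .
\]
Multiplying \eqref{rec} by $(2r)^d/n$, we obtain
\[
\frac{(2r)^dD(2r)}n\le\frac H4+C_2+\frac{C_2H}r\qquad\text{for }r_0\le r\le\rho,
\]
with $C_2=C_2(d)$. The right-hand side is at most $H/2+C_2$ once $r\ge r_1:=\max\{r_0,4C_2\}$. For $s\le2r_1$, Proposition \ref{P-total} gives $s^dD(s)/n\le C$. Hence $H\le H/2+C$, which is the bound for $D(r)$.

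For $r\ge4$ the other two bounds follow from \eqref{VD}. For $r<4$ they follow from $V(r)\le Cn$ and $Z(r)\le n$.
\end{proof}

\section{Growth of the coloured region}

Here we prove Theorem \ref{T1}. It is convenient to count time in steps. Put $T_0:=0$ and $T_k:=\tau_1+\dots+\tau_k$, and list the steps of all the particles in chronological order. Let $W_t$ be the sum of the signed increments $\ep_k(S_{j+1}^k-S_j^k)$ over the first $t$ steps. Given the past, each signed increment is a uniformly distributed unit vector of $\Z^d$. Hence $(W_t)$ is a simple random walk.

If $t=T_k+j$ with $0\le j<\tau_{k+1}$, then
\begin{equation}\label{W}
W_t=\sum_x\nu_k(x)\,x+\ep_{k+1}S_j^{k+1},\qquad S_j^{k+1}\in A_k .
\end{equation}
Since $T_k\ge k$ and $|\nu_k|\le1$, it follows that
\begin{equation}\label{W-A}
\max_{t\le n}|W_t|\le2\sum_{x\in A_n}|x|\le2R_n|A_n| .
\end{equation}

\subsection{The outer ball}
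Theorem \ref{T-main} says that only about $\rho^d$ particles leave $B_\rho$. It remains to rule out long thin arms. We use a crossing argument of the kind that is standard for internal aggregation; compare \cite{LBG,DLYY}.

\begin{proposition}\label{P-outer}
$\PP(R_n\ge K\rho)\le C/K$ for all $K\ge1$.
\end{proposition}

\begin{proof}
Let $A$ be a set of at most $z$ sites, where $z\ge1$. A simple random walk with any starting point lies in $A$ at time $t$ with probability at most $Czt^{-d/2}$. This is at most $1/2$ for some $t\le Cz^{2/d}$, so by the Markov property the exit time from $A$ has mean at most $Cz^{2/d}$. The mean squared displacement at any earlier stopping time obeys the same bound. Hence, for $h>0$,
\begin{equation}\label{cross}
\PP\big(\text{the walk stays in $A$ until it has moved a distance $h$}\big)\le Cz^{2/d}h^{-2}.
\end{equation}

Let $L\ge1$, and define
\[
z_i:=2^{-i}(L\rho)^d,\qquad h_i:=2^{-i/(2d)}L^2\rho,\qquad s_0:=\rho,\qquad s_{i+1}:=s_i+2h_i+1 .
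\]
Let $I$ be the first index with $z_I<1$. For $i<I$ we have $h_i\ge1$, and so $s_I\le CL^2\rho$.

Fix $i<I$ and consider the first $\lfloor z_i\rfloor$ particles that leave $B_{s_i}$. While one of them is walking, there are at most $z_i$ coloured sites outside $B_{s_i}$. In order to leave $B_{s_{i+1}}$, the particle must first leave $B_{s_i+h_i}$, and must then move a distance $h_i$ through coloured sites outside $B_{s_i}$. By \eqref{cross} and the strong Markov property, the conditional probability of this is at most
\[
Cz_i^{2/d}h_i^{-2}=CL^{-2}2^{-i/d}.
\]
Markov's inequality therefore gives
\[
\PP\big(Z(s_i)\le z_i,\ Z(s_{i+1})>z_{i+1}\big)\le CL^{-2}2^{-i/d}.
\]
Also $\PP(Z(s_0)>z_0)\le CL^{-d}$ by Theorem \ref{T-main}. Summing these bounds, we find that $Z(s_I)=0$ with probability at least $1-CL^{-2}$. Thus $\PP(R_n\ge CL^2\rho)\le CL^{-2}$, as required.
\end{proof}

\subsection{The inner ball}
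As in the theory of internal aggregation \cite{LBG,JLS}, we detect an uncoloured site $z$ by a martingale built from a function that is harmonic away from $z$. We also need Freedman's inequality \cite{Fr}: if a martingale $M$ with $M_0=0$ has increments bounded by $b$ and predictable quadratic variation $\langle M\rangle$, then for $x,y>0$,
\begin{equation}\label{freedman}
\PP\big(|M_t|\ge x\text{ and }\langle M\rangle_t\le y\text{ for some }t\big)\le2\exp\Big(-\frac{x^2}{2(y+bx)}\Big).
\end{equation}

\begin{proposition}\label{P-inner}
$\displaystyle\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \PP(B_{\delta\rho}\not\subset A_n)=0$.
\end{proposition}

\begin{proof}
Fix $K\ge1$, and put $R:=K\rho$ and $\cE:=\{A_n\subset B_R\}$. By Proposition \ref{P-outer}, it suffices to prove the statement for the event $\cE\cap\{B_{\delta\rho}\not\subset A_n\}$. We take $\delta<1$, $\gamma:=1/(50d)$, and $n$ large depending on $K$.

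For $z\in B_\rho\setminus\{0\}$, let $N_t^z$ be the sum over the first $t$ steps of
\[
\ep_k\big(g(z-S_{j+1}^k)-g(z-S_j^k)+\one\{S_j^k=z\}\big).
\]
This is a martingale whose increments are bounded by $C$. Suppose that $\cE$ holds and $z\notin A_n$. Then none of the first $T_n$ steps starts at $z$. For $t=T_k+j\le T_n$ with $0\le j<\tau_{k+1}$, we thus have $N_t^z=G\eta(z)$, where
\[
\eta=\nu_k+\ep_{k+1}\big(\one_{S_j^{k+1}}-\one_0\big).
\]
The function $\eta$ has sum zero, is bounded by $2$ and is supported in $B_R$. By \eqref{g}, on the event $\cE\cap\{z\notin A_n\}$ we therefore have
\begin{equation}\label{N-small}
\max_{t\le T_n}|N_t^z|\le2\sum_{y\in B_{2R}}\big|g(y)-g(\lceil R\rceil e_1)\big|\le C_3R^2,
\end{equation}
where $C_3=C_3(d)$.

\smallskip
{\bf Step 1:} We treat the sites with $0<|z|<\rho^{1-\gamma}$.

The first step of each particle adds at least $c|z|^{2-2d}$ to $\langle N^z\rangle$. For large $|z|$ this follows from \eqref{gradg}. For the finitely many other $z$, we may assume by symmetry that $z_1>0$. The function $y\mapsto g(y-e_1)-g(y+e_1)$ vanishes on $\{y_1=0\}$ and at infinity, and its Laplacian on $\{y_1>0\}$ is $-\one_{e_1}$. It is therefore positive at $z$, so the first step has positive variance.

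Divide the particles into consecutive blocks of $\ell:=\lceil C_4R^4|z|^{2d-2}\rceil$ particles. Suppose that $|N^z|\le C_3R^2$ at the start of a block, and let $p$ be the conditional probability that this inequality persists throughout the block. Stopping $N^z$ when the inequality fails or the block ends, we get
\[
c|z|^{2-2d}\,\ell\,p\le(2C_3R^2+C)^2 .
\]
So $p\le1/2$ if $C_4=C_4(d)$ is large. By \eqref{N-small},
\[
\PP\big(\cE\cap\{z\notin A_n\}\big)\le2^{-\lfloor n/\ell\rfloor},\qquad n/\ell\ge cK^{-4}\rho^{\gamma(2d-2)} .
\]
The sum of these probabilities over $0<|z|<\rho^{1-\gamma}$ tends to $0$ as $n\to\infty$.

\smallskip
{\bf Step 2:} We bound the number of visits to distant sites.

Put $s:=\rho^{1-2\gamma}$ and $U(y):=\sum_{k,j}\one\{S_j^k=y\}$. By Proposition \ref{P-total}, Theorem \ref{T-main} and Markov's inequality, with probability tending to one,
\begin{equation}\label{good1}
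T_n\le n\rho^{\gamma/2},\qquad \sum_{y\notin B_s}U(y)\le ns^{-d}\rho^\gamma,\qquad Z(s)\le z_*:=\rho^{d+(2d+5)\gamma}.
\end{equation}
We claim that on $\cE$, apart from an event of probability tending to zero, we also have
\begin{equation}\label{good2}
U(y)\le\rho^{13/4}\qquad\text{whenever }|y|\ge\rho^{1-\gamma}/2 .
\end{equation}

Fix such a site $y\in B_R$. A walk that has just left $B_s$ goes on to visit $y$ with probability at most $C\rho^{(1-\gamma)(2-d)}$. This is trivial for $d=2$, and follows from \eqref{g} for $d\ge3$. Among the first $\lfloor z_*\rfloor$ particles that leave $B_s$, the number that visit $y$ is thus dominated by a binomial variable with mean at most $C\rho^{2+(3d+3)\gamma}$. Since $(3d+3)\gamma<1/8$, Chernoff's bound shows that this number exceeds $\rho^{17/8}$ with probability at most $e^{-\rho}$.

Next, a walk at $y$ leaves $B_R$ before returning to $y$ with probability at least $c/R$, by the gambler's ruin estimate for its first coordinate. So a given particle visits $y$ more than $\rho^{9/8}$ times before leaving $B_R$ with probability at most $C\exp(-c\rho^{1/8}/K)$. A union bound over the sites of $B_R$ and the $n$ particles proves the claim.

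\smallskip
{\bf Step 3:} We treat the sites with $\rho^{1-\gamma}\le|z|<\delta\rho$.

For such $z$ put
\[
M_t^z:=N_t^z-b_d\frac{z\cdot W_t}{|z|^d},\qquad w_z:=\sqrt n\,|z|^{1-d}\ge\delta^{1-d}\rho^2 .
\]
By \eqref{gradg}, a step from $y$ changes the martingale $M^z$ by at most
\[
\begin{cases}
Cs|z|^{-d}&\text{if }y\in B_s,\\
C|z|^{1-d}&\text{if }s\le|y|<|z|/2,\\
C|z|^{1-d}+C(1+|z-y|)^{1-d}&\text{if }|y|\ge|z|/2 .
\end{cases}
\]
If $\cE$, \eqref{good1} and \eqref{good2} hold, it follows that for large $n$,
\begin{align*}
\langle M^z\rangle_{T_n}&\le C\Big(n\rho^{\gamma/2}s^2|z|^{-2d}+ns^{-d}\rho^\gamma|z|^{2-2d}+\rho^{13/4}\log R\Big)\\
&\le Cw_z^2\big(\rho^{-3\gamma/2}+\rho^{-1}+\rho^{-1/2}\big)\le\rho^{-\gamma}w_z^2 .
\end{align*}
We apply \eqref{freedman} with $x=\rho^{-\gamma/4}w_z$ and $y=\rho^{-\gamma}w_z^2$, which gives the bound $2\exp(-c\rho^{\gamma/2})$, and we sum over $z$. Thus on $\cE$, apart from an event of probability tending to zero,
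\[
\max_{t\le T_n}|M_t^z|\le\rho^{-\gamma/4}w_z\qquad\text{for all $z$ with }\rho^{1-\gamma}\le|z|<\delta\rho .
\]
If in addition one of these sites is not in $A_n$, then \eqref{N-small} and $T_n\ge n$ give
\[
Y_n:=\min_{u\in\R^d,\,|u|=1}\ \max_{t\le n}\frac{|u\cdot W_t|}{\sqrt n}
\le\frac{C_3R^2+\rho^{-\gamma/4}w_z}{b_dw_z}\le C\big(K^2\delta^{d-1}+\rho^{-\gamma/4}\big).
\]
By Donsker's theorem, $Y_n$ converges in law to the corresponding functional $Y$ of a Brownian motion on $[0,1]$. Almost surely this path lies in no hyperplane, so $Y>0$. Together with Step 1, this gives
\[
\limsup_{n\to\infty}\PP\big(\cE\cap\{B_{\delta\rho}\not\subset A_n\}\big)\le\PP\big(Y\le CK^2\delta^{d-1}\big),
\]
and the right-hand side tends to $0$ as $\delta\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
(i) Propositions \ref{P-outer} and \ref{P-inner} give the statement for all $n$ larger than some $n_0(p)$. To cover $n\le n_0$, enlarge $K$ so that $B_{\rho_n/K}=\{0\}$ for these $n$.

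(ii) The lower bound follows from (i) with $p=1/2$. By \eqref{AV} and Theorem \ref{T-main} with $r=\rho$, we have $\E|A_n|^{1+2/d}\le C\rho^{d+2}$. Jensen's inequality gives the upper bound.

(iii) Let $\alpha\in(0,1/2)$. Proposition \ref{P-outer} gives $\PP(R_n\ge n^\alpha\rho_n)\le Cn^{-\alpha}$. The walk $W$ leaves a ball of radius $b$ in mean time at most $(b+1)^2$, so \eqref{W-A} gives
\[
\PP\big(2R_n|A_n|<n^{1/2-\alpha}\big)\le Cn^{-2\alpha}.
\]
Both bounds are summable along $n=2^i$, and $R_n$ and $|A_n|$ are nondecreasing. By the Borel--Cantelli lemma, almost surely
\[
R_n\le n^{1/(2d+2)+o(1)},\qquad R_n|A_n|\ge n^{1/2-o(1)} .
\]
Since $|A_n|\le CR_n^d$, both limits follow.
\end{proof}

\section{Displacement and large-scale structure}

The remaining two theorems follow by combining the upper bounds above with the fluctuations of the walk $W$.

\subsection{The displacement of a typical particle}

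\begin{proof}[\bf Proof of Theorem \ref{T2}]
The first assertion is Proposition \ref{P-total}. The upper bound follows from Theorem \ref{T-main}, because $\sum_{k\le n}\PP(|X_k|\ge r)\le r^{-2}V(r)$.

For the lower bound, let $r\ge1$, $k\ge0$ and $b\ge1$. Then
\[
W_{T_{k+b}}-W_{T_k}=\sum_{x\in B_r}\big(\nu_{k+b}(x)-\nu_k(x)\big)x+\sum_{i=k+1}^{k+b}\ep_iX_i\one\{X_i\notin B_r\}.
\]
The first sum has norm at most $Cr^{d+1}$. The variable $T_{k+b}-T_k$ is a stopping time for the process restarted at $T_k$. It has finite mean and is at least $b$. Since the norm of a simple random walk is a submartingale with bounded increments,
\[
\E|W_{T_{k+b}}-W_{T_k}|\ge\E|W_b|\ge c\sqrt b .
\]
Taking $b:=\lceil C_5r^{2d+2}\rceil$ with $C_5=C_5(d)$ large, we conclude that
\[
\E\sum_{i=k+1}^{k+b}|X_i|\,\one\{X_i\notin B_r\}\ge r^{d+1}.
\]
If $r\le c\rho$ with $c$ small, then $b\le n$, and $\{1,\dots,n\}$ contains at least $n/(2b)$ disjoint blocks of length $b$. Summing over these blocks and using the Cauchy--Schwarz inequality, we get
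\[
cnr^{-d-1}\le\E\sum_{i\le n}|X_i|\,\one\{X_i\notin B_r\}\le V(r)^{1/2}\Big(\sum_{i\le n}\PP(|X_i|\ge r)\Big)^{1/2}.
\]
Since $V(r)\le Cnr^{-d}$, the last sum is at least $cnr^{-d-2}$.
\end{proof}

\subsection{Randomness and separation of the colours}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
(i) By \eqref{W-A} we have $|W_n|\le CR_n^{d+1}$. Since $\rho_n^{d+1}=\sqrt n$,
\[
\PP(R_n\ge K\rho_n)\ge\PP\big(|W_n|\ge CK^{d+1}\sqrt n\big),
\]
and the right-hand side has a positive limit by the central limit theorem. If $R_n/a_n\to1$ in probability, then $a_n/\rho_n$ is bounded by Proposition \ref{P-outer}. Then $\PP(R_n\ge K\rho_n)\to0$ for large $K$, which is a contradiction.

(ii) Fix $K\ge1$ and an integer $\ell\ge1$, and consider the event
\[
\cE_{K,\ell}:=\Big\{A_n\subset B_{K\rho},\ \max_{k\le n}|P_k|\le\sqrt n/\ell\Big\}.
\]
Let $J_k:=\sum_{x\in A_k}\kappa(x)\,x$. By \eqref{nu}, $2\sum_x\nu_k(x)x=P_k+J_k$. The first colour of a site never changes, so on $\cE_{K,\ell}$,
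\[
\sum_{k\le n}|J_k-J_{k-1}|=\sum_{x\in A_n}|x|\le CK^{d+1}\sqrt n .
\]
For $t\le n$ let $k(t):=\max\{k:T_k\le t\}$, which is nondecreasing and at most $n$. By \eqref{W}, on $\cE_{K,\ell}$ and for large $n$,
\[
|2W_t-J_{k(t)}|\le\sqrt n/\ell+2K\rho\le2\sqrt n/\ell .
\]
With $t_i:=\lfloor in/\ell\rfloor$, the event $\cE_{K,\ell}$ therefore implies
\[
\frac2{\sqrt n}\sum_{i=1}^\ell|W_{t_i}-W_{t_{i-1}}|\le CK^{d+1}+4 .
\]
As $n\to\infty$, the left-hand side converges in law to $2(d\ell)^{-1/2}\sum_{i\le\ell}|\xi_i|$, where the $\xi_i$ are independent standard Gaussian vectors in $\R^d$. This tends to infinity in probability as $\ell\to\infty$. Hence $\limsup_n\PP(\cE_{K,\ell})\to0$ as $\ell\to\infty$, for each $K$. By Proposition \ref{P-outer}, the limit in (ii) is at most $C/K$, and $K$ is arbitrary.
\end{proof}

\section{Declarations}

\noindent{\bf Data availability:} No data or computer calculations are used in this work.

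\end{document}
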